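# Reed's bound with ε = 1/3 − o(1), and the threshold for Kempe equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ have maximum degree $\Delta$ and clique number $\omega$. We prove that if $k\ge \frac23(\Delta+1)+\frac13\omega+o(\Delta+1-\omega)$, then $G$ is $k$-choosable and all its $k$-colourings are Kempe equivalent. The first statement raises the best known constant towards Reed's conjecture from $0.119$ to $1/3-o(1)$. The second proves the recolouring version of Reed's conjecture asymptotically, with the optimal constant; no positive constant was known. We also prove a local list version of Reed's bound with constant $1/5$ for all graphs. The upper bounds have elementary, deterministic proofs.

## 1. Introduction

A *Kempe chain* of a colouring is a component of the subgraph induced by two colours. A *Kempe change* exchanges the two colours on one chain. A graph is *$k$-recolourable* if any two of its $k$-colourings are linked by Kempe changes.

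Las Vergnas and Meyniel [13] proved that every graph is $k$-recolourable for $k\ge\Delta+1$. Mohar's conjecture on the case $k=\Delta$ was settled by Feghali, Johnson and Paulusma [7] for cubic graphs, where the prism is an exception, and by Bonamy, Bousquet, Feghali and Johnson [2] for larger degrees. This is the recolouring analogue of Brooks' theorem.

Below $\Delta$, the central problem is Reed's conjecture [14] that
$$\chi\le\lceil(1-\varepsilon)(\Delta+1)+\varepsilon\omega\rceil$$
holds with $\varepsilon=1/2$. Reed proved this for some $\varepsilon>0$. For large $\Delta$, the constant was raised to $1/26$ by Bonamy, Perrett and Postle [4]. Delcourt and Postle [5] announced $1/13$, also for the list chromatic number $\chi_\ell$. The best previous value we know is $0.119$, due to Hurley, de Joannis de Verclos and Kang [9]. All these proofs are probabilistic.

Bonamy, Kaiser and Legrand-Duchesne asked for which $\varepsilon$ that many colours, or more, guarantee recolourability (see [6]). A construction of Bonamy, Heinrich, Legrand-Duchesne and Narboni [3] shows that $\varepsilon\le1/3$. De Meyer, Legrand-Duchesne, León, Planken and Tamitegama [6] conjectured that $\varepsilon=1/3$ works, and noted that no positive value was known.

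Put $\psi(x)=(x\log(x+2))^{2/3}$.

**Theorem 1.** There is an absolute constant $C$ such that every graph with maximum degree $\Delta$ and clique number $\omega$ is $k$-choosable and $k$-recolourable whenever
$$k\ \ge\ \tfrac23(\Delta+1)+\tfrac13\omega+C\,\psi(\Delta+1-\omega).$$

**Corollary 2.**

1. For every $0<\varepsilon<1/3$, all graphs of sufficiently large maximum degree satisfy $\chi\le\chi_\ell\le\lceil(1-\varepsilon)(\Delta+1)+\varepsilon\omega\rceil$.
2. For every $0<\varepsilon<1/3$ there is a constant $c$ such that every graph is $k$-recolourable for all $k\ge(1-\varepsilon)(\Delta+1)+\varepsilon\omega+c$.
3. For some $\varepsilon>0$, statement 2 holds with $c=0$.

Statement 2 fails for every $\varepsilon>1/3$, by the following form of the construction in [3]. Take $k$ independent pairs $\{a_i,b_i\}$ and insert three of the four possible edges between any two pairs. Among the first three pairs omit $b_1a_2$, $b_2a_3$ and $b_3a_1$. Choose the other omitted edges uniformly and independently. With high probability, $\Delta=(3/2+o(1))k$ and $\omega=O(\log k)$. Any two pairs induce a connected graph, so Kempe changes never alter the partition into pairs. The three specified non-edges give a different partition into $k$ independent pairs.

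We also obtain an explicit local bound. Let $\omega(z)$ be the size of a largest clique containing $z$.

**Theorem 3.** If $|L(z)|>\frac45(d(z)+1)+\frac15\omega(z)$ for every vertex $z$, then $G$ is $L$-colourable.

Kelly and Postle [10] proved such a statement with constant $1/330$, assuming that $\Delta$ is large and $|L(z)|\ge\omega(z)+\log^{10}\Delta$.

We do not prove Reed's conjecture itself, nor the conjecture of [6] without an error term.

**Method.** We shift colours along a path towards an uncoloured vertex, a classical device. We then count the endpoints of such paths, in the spirit of work on multi-step Vizing chains [1, 8]. The main new step shows that certain choices for continuing a path form a clique. The remaining choices force exponential growth, which is impossible in a finite graph.

Apart from the result of [13] above, we use only the following theorem, applied as by King and Reed [12].

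**King's theorem [11].** A graph with $\omega>\frac23(\Delta+1)$ has an independent set meeting every maximum clique.

## 2. Routes and the search tree

Let $G$ be a finite graph with lists $L$. All colourings are proper and respect the lists. A *move* is a Kempe change on at most three vertices that respects the lists. Two colourings are *equivalent* if they are linked by moves.

Call $(G,L)$ *extendable* if, for every vertex $v$, every colouring of $G-v$ is equivalent in $G-v$ to one that extends to $v$. A vertex set is *$t$-sparse* if every vertex of $G$ has at most $t$ neighbours in it.

Until Section 6, $\Delta$, $g$ and $r\ge1$ are integers with
$$\Delta(G)\le\Delta,\qquad \omega(G)\le\Delta+1-g,\qquad |L(z)|\ge\Delta+1-r\quad\text{for all }z. \tag{1}$$
These conditions pass to induced subgraphs.

### Loose vertices and arcs

Fix a vertex $v$ and a colouring $\alpha$ of $G-v$. A colour is *free* at $z$ if it lies in $L(z)$ and appears neither on $z$ nor on a neighbour of $z$. To *free $v$* is to reach a colouring of $G-v$ in which $v$ has a free colour. Assume that $v$ has none in $\alpha$.

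A vertex is *loose* if it has a free colour, and *tight* otherwise. In particular, $v$ is tight. Each loose vertex *designates* one of its free colours.

Each vertex $z$ has a set $R(z)$ of *reserved* colours. It consists of the colours designated by loose neighbours of $z$, and possibly some *extra* colours, which are needed only in Section 5. If we recolour only tight vertices, and none receives a colour reserved at it, then every loose vertex stays loose.

For tight $z$, there is an *arc* $z\to x$ if $x\ne v$ is a neighbour of $z$, $\alpha(x)\in L(z)$, and no other neighbour of $z$ has colour $\alpha(x)$. We call $z$ the *tail* and $x$ the *head*.

A tight vertex $z$ sees at least $|L(z)|-1$ colours of its list. If $p$ arcs leave it, then $d(z)\ge2(|L(z)|-1)-p$. Since $d(z)\le|L(z)|-1+r$, we get
$$p\ge|L(z)|-1-r\qquad\text{and}\qquad d(z)-p\le2r. \tag{2}$$

### Routes

In a path $v=u_0\to u_1\to\dots\to u_m$ of distinct tight vertices, each $u_i$ with $i<m$ *claims* the colour $\alpha(u_{i+1})$. The path is a *route* if no vertex claims a colour reserved at it, and no two adjacent vertices of $G$ claim the same colour.

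The route is *intact* in a colouring $\beta$ of $G-v$ if $\beta$ agrees with $\alpha$ on it and each $u_{i+1}$ is still the only neighbour of $u_i$ with its colour. Giving an independent set of loose vertices their designated colours leaves every route intact.

**Lemma 4.** Let a route $P$ with end $u_m$ be intact in $\beta$. Suppose that a colour $c$ is free at $u_m$ in $\beta$ and is not claimed by a neighbour of $u_m$ on $P$. Then, starting from $\beta$, moves on vertices of $P$ free $v$.

*Proof.* This is trivial if $m=0$. Otherwise give $u_m$ colour $c$, and then give $u_{m-1},\dots,u_1$ their claimed colours in turn. When we reach $u_i$, its claimed colour is free: the only neighbour that held it has been recoloured, and no neighbour has received it. The same applies to $u_0=v$. ∎

### The tree

We grow a tree $T$ rooted at $v$, one layer at a time, so that every root path is a route. When $z$ enters $T$, we choose a set $X(z)$ of *excluded* colours. It must contain every colour claimed on the root path of $z$ by a neighbour of $z$ at least three generations above $z$.

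An arc $z\to x$ is *good* if $z\in T$, $x$ is tight and $\alpha(x)\notin X(z)\cup R(z)$. The next layer consists of all heads of good arcs from the current layer that are not yet in $T$. Each takes the tail of one such arc as its parent.

If $x$ becomes a child of $z$, its root path is a route. Indeed, the parent of $z$ claims $\alpha(z)\ne\alpha(x)$. The grandparent claims the colour of the parent, which is not $\alpha(x)$ because $z\to x$ is an arc. The set $X(z)$ handles all earlier ancestors.

**Lemma 5.** Let $z\in T$ and $c\in L(z)\setminus X(z)$. If $c$ appears neither on $z$ nor on a tight neighbour of $z$, then $v$ can be freed by moves on the root path of $z$ and on the neighbours of $z$ coloured $c$.

*Proof.* As above, no ancestor adjacent to $z$ claims $c$. The neighbours coloured $c$ are loose and independent. Give them their designated colours and apply Lemma 4. ∎

For a parameter $\lambda>1$, put $\rho(z)=\lambda^{-\operatorname{depth}(z)}$ and $W=\sum_{z\in T}\rho(z)$. Every good arc $z\to x$ has $x\in T$ and
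$$\rho(z)\le\lambda\rho(x). \tag{3}$$
Unless stated otherwise, sums are over $z\in T$.

## 3. The main count

**Proposition 6.** Let $j\ge1$ and $s\ge0$ be integers, let $\lambda^j\ge(\Delta+1)^6$, and suppose that
$$g>3r+2(\lambda-1)r+\lambda(j^2+j)+2j+s+1. \tag{4}$$
Take any colouring $\alpha$ of $G-v$, any designated colours, and at most $s$ extra reserved colours at each vertex. Then one of the following holds.

- **(a)** Moves on a $(j+6)$-sparse set free $v$.
- **(b)** Two moves recolour at most five tight vertices and make one of them loose. Each recoloured vertex is the end of a $(j+1)$-sparse route and receives a colour not reserved at it.

*Proof.* Suppose that both fail. In particular, $v$ is tight.

Call an ancestor of $z$ *remote* if it is at least $j$ generations above $z$. Let $F(z)$ be the set of colours on $z$ and its non-remote ancestors, so $|F(z)|\le j$. Call $z$ *clean* if no remote ancestor is within distance $5$ of $z$ in $G$.

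Grow $T$ with $X(z)=F(z)$ for clean $z$, and with all colours excluded at unclean $z$. Only clean vertices then have good outgoing arcs. Consequently the root path of a clean vertex is $j$-sparse, and every root path is $(j+1)$-sparse.

Each vertex has at most $(\Delta+1)^5$ vertices within distance $5$. Therefore
$$\sum_{z\text{ unclean}}\rho(z)\le(\Delta+1)^5\lambda^{-j}W\le \frac{W}{\Delta+1}. \tag{5}$$

Consider a good arc $x\to z$ with $x\neq v$, and put $c=\alpha(x)$. Call it

- *simple* if $c\in L(z)$ and, apart from $x$, the vertex $z$ has either no neighbour coloured $c$ or exactly one, which is loose;
- *forked* if $c\in L(z)\setminus R(z)$, the vertex $z$ has exactly two neighbours coloured $c$, and both have good arcs to $z$.

All other good arcs, including those from $v$, are *plain*.

**Claim A.** *Two forked arcs with the same tail have adjacent heads.*

Suppose that $x\to z$ and $x\to z'$ are forked and $zz'$ is not an edge. Let $x,z,z'$ have colours $c,b,b'$. Let $y$ and $y'$ be the other neighbours coloured $c$ of $z$ and $z'$, respectively.

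The set $\{x,z,y\}$ is a Kempe chain; exchange its colours. Since $z$ and $z'$ are non-adjacent, the $\{b',c\}$-chain containing $z'$ is now $\{z',y'\}$, or $\{z'\}$ if $y'=y$. Exchange its colours too.

Now $b'$ is free at $x$, since $z'$ has left that colour and $y'$ is not adjacent to $x$. All recoloured vertices lie in $T$ and receive unreserved colours from their lists. Thus (b) holds, a contradiction. This proves Claim A.

Call a simple arc $x\to z$ *exceptional* if some other simple or forked arc from $x$ has its head non-adjacent to $z$.

**Claim B.** *At most $j^2+j$ exceptional arcs enter any vertex $z$.*

List these arcs as $x_i\to z$, with witnesses $x_i\to z_i$. Put $c_i=\alpha(x_i)$ and $b_i=\alpha(z_i)$. The $c_i$ are distinct because the arcs are simple. Also $b_i\notin F(x_i)$ because the witnesses are good. We show that
$$F(x_l)\cap\{b_i,c_i\}\ne\varnothing\qquad\text{for all }i,l. \tag{6}$$

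Suppose that (6) fails for $i,l$. Let $P$ be the root path of $x_l$ followed by $z$. Since $x_l$ is clean and $\alpha(z)\notin F(x_l)\cup R(x_l)$, this is a route.

Give the loose neighbours of $z$ and $z_i$ coloured $c_i$ their designated colours. There are at most two of them, and $P$ stays intact. They are not adjacent to any vertex coloured $c_i$. Hence the $\{b_i,c_i\}$-chain containing $z_i$ now consists of $z_i$, $x_i$ and, if the witness is forked, the other neighbour of $z_i$ coloured $c_i$. Exchange its colours. Since $z_i$ is not adjacent to $z$, the colour $c_i$ becomes free at $z$.

This exchange affects only vertices within distance $4$ of $x_l$. The vertices of $P$ within distance $5$ of $x_l$ have their colours and claims in $F(x_l)\cup\{\alpha(z)\}$. This set contains neither $b_i$ nor $c_i$. So $P$ is still intact, and no neighbour of $z$ on $P$ claims $c_i$. Lemma 4 frees $v$. Only $P$ and at most five other vertices were recoloured, so (a) holds. This contradiction proves (6).

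Fix $l$. At most $j$ indices $i$ have $c_i\in F(x_l)$. By (6), all others have $b_i\in F(x_l)$, so they fall into at most $j$ groups according to $b_i$. Let $l'$ belong to one group. As $b_{l'}\notin F(x_{l'})$, (6) gives $c_i\in F(x_{l'})$ throughout that group. Each group therefore has at most $j$ members. This proves Claim B.

Let $o(z)$ be the number of good arcs leaving $z$, and $i(z)$ the number of plain arcs entering $z$. A good arc whose reverse is an arc is simple. Hence (2) gives $i(z)\le2r$.

**Claim C.** *If $z$ is clean, then $o(z)-i(z)\ge\Delta-3r-2j-s$.*

Consider a colour $c\in L(z)$ that is not the colour of $z$. Let it appear on $t$ tight and $m$ loose neighbours, so $t+m\ge1$. Let $o_c$ and $i_c$ be the contributions of these neighbours to $o(z)$ and $i(z)$. We check that
$$o_c-i_c\ \ge\ 3-2t-m-\mathbf 1_{c\in R(z)}-2\cdot\mathbf 1_{c\in F(z)}. \tag{7}$$

- If $t=0$, the left side is $0$. Since (a) fails, Lemma 5 gives $c\in F(z)$ or $m\ge3$.
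- If $t=1$ and $m\le1$, then $i_c=0$. If moreover $m=0$ and $c\notin R(z)\cup F(z)$, then $o_c=1$.
- If $t=1$ and $m\ge2$, then $i_c\le1$.
- If $t=2$, then $i_c\le2$. If also $m=0$ and $c\notin R(z)$, then $i_c\le1$, because two good incoming arcs would be forked.
- If $t\ge3$, then $i_c\le t\le2t-3$.

Sum (7) over $c$. Each neighbour not yet counted contributes at most $1$ to $i(z)$, and nothing if it is loose. Also $|R(z)|$ is at most $s$ plus the number of loose neighbours. Thus every neighbour costs at most $2$ in total, and
$$o(z)-i(z)\ge3(|L(z)|-1)-2d(z)-s-2j.$$
Claim C follows from (1).

We now finish the proof. For each $x$, the heads of its forked arcs and its non-exceptional simple arcs form a clique, by Claim A and the definition of exceptional. There are at most $\omega(G)-1\le\Delta-g$ of them. Count all remaining good arcs at their heads, using (3) and Claim B:
$$\sum\rho(z)o(z)\le(\Delta-g)W+\lambda\sum\rho(z)\bigl(i(z)+j^2+j\bigr).$$
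Since $i(z)\le2r$, this gives
$$\sum\rho(z)\bigl(o(z)-i(z)\bigr)\le\bigl(\Delta-g+2(\lambda-1)r+\lambda(j^2+j)\bigr)W.$$

An unclean vertex has $o(z)-i(z)\ge-2r$, so it falls short of the bound in Claim C by at most $\Delta$. By (5), the left side is therefore at least $(\Delta-3r-2j-s-1)W$. This contradicts (4). ∎

**Choice of parameters.** Suppose that $\Delta<1000r^4$. Put
$$a=6\ln(1000r^4),\qquad j=\lceil(ra)^{1/3}+a\rceil,\qquad\lambda=e^{a/j}. \tag{8}$$
Then $\lambda^j\ge(\Delta+1)^6$, $\lambda\le e$ and $\lambda-1\le2a/j$. Both $j^2$ and $(\lambda-1)r$ are $O(\psi(r))$. So the right side of (4) is $3r+s+O(\psi(r))$.

## 4. Removing the dependence on Δ

Suppose that $(G,L)$ is not extendable. Fix $v$ and an equivalence class of colourings of $G-v$, none of which extends to $v$. In this class choose $\alpha$ with as many loose vertices as possible. Use no extra reserved colours, and take each $X(z)$ as small as permitted. We call this the *extremal setting*.

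For $z\in T$, define:

- $\ell(z)$, the number of neighbours that are ancestors at least three generations above $z$, so that $|X(z)|\le\ell(z)$;
- $A(z)$, the set of tight neighbours that are not heads of arcs from $z$;
- $B(z)$, the set of tight heads of arcs from $z$ that are not good;
- $h(z)$, the number of colours designated by at least two loose neighbours of $z$.

Every neighbour of $z$ that is a descendant at least three generations below $z$ lies in $A(z)\cup B(z)$.

**Lemma 7.** In the extremal setting, at most $\ell(z)$ arcs from $z\in T$ have loose heads. Moreover,
$$|B(z)|+h(z)\le r+\ell(z),\qquad |A(z)|+|B(z)|+h(z)\le2r+\ell(z).$$

*Proof.* We omit the argument $z$. Let $b$ count the colours of $L(z)$ appearing neither on $z$ nor on a tight neighbour. By Lemma 5 they all lie in $X$. So at most $b\le\ell$ arcs have loose heads.

Let $m$ be the number of loose neighbours. We have $|B|\le|R|+\ell-b$ and $|R|+h\le m$. Hence $|B|+h\le m-b+\ell$.

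There are at least $|L(z)|-1-b$ tight neighbours, so $m-b\le r$. This gives the first inequality. At least $m-b$ loose neighbours are not heads of arcs from $z$, so $|A|+m-b\le2r$ by (2). This gives the second. ∎

**Proposition 8.** If $\Delta\ge1000r^4$ and $g>3r$, then $(G,L)$ is extendable.

*Proof.* Otherwise work in the extremal setting, with $\lambda=4r$. Let $H$ be the graph on the tight vertices in which $yz$ is an edge if $y\to z$, $z\to y$, $\alpha(z)\notin R(y)$ and $\alpha(y)\notin R(z)$. Then
$$x\to y,\quad yz\in E(H),\quad x\ne z\qquad\Longrightarrow\qquad xz\in E(G). \tag{9}$$
Otherwise, exchanging the colours of $y$ and $z$ would give $x$ a free colour and keep all loose vertices loose.

Call a vertex *rich* if its degree in $H$ is at least $2\Delta/3$. For rich $x$, let $K(x)$ consist of $N_H(x)$ and the rich heads of arcs from $x$. We claim that $K(x)$ is a clique.

By (9), $N_H(x)$ is a clique, and $N_H(y)\subseteq N_G[x]$ for every rich head $y$. Thus each $y'\in K(x)$ has at least $2\Delta/3$ neighbours in $N_G[x]$. By (2), it has arcs to all but $2r$ of them. Let $y\ne y'$ be a rich head. Since $4\Delta/3-2r>\Delta+1$, the vertex $y'$ has an arc into $N_H(y)$. So $y'$ is adjacent to $y$ by (9). This proves the claim, and hence $|K(x)|\le\Delta-g$.

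Put $\Lambda=\sum\rho(z)\ell(z)$. Counting at the ancestors and using Lemma 7 gives $\Lambda\le\lambda^{-3}(2rW+\Lambda)$. Hence $\Lambda\le W/(31r^2)$ and $(2+\lambda)\Lambda\le W/5$.

By (2) and Lemma 7, at least $\Delta-3r-2\ell(z)$ good arcs leave each $z\in T$. A good arc into $z$ that is not an edge of $H$ has its tail in $A(z)\cup B(z)$. There are at most $2r+\ell(z)$ such arcs.

Let $N$ be the total weight of the non-rich vertices of $T$. Counting their outgoing good arcs outside $H$, with (3), gives
$$(\Delta/3-3r)N\le2\Lambda+\lambda(2rW+\Lambda)\le9r^2W.$$
So $N\le W/(36r^2)$.

From a rich vertex $x\in T$, at least $g-3r-2\ell(x)$ good arcs end outside $K(x)$. These arcs are outside $H$ and have non-rich heads. Hence
$$(g-3r)(W-N)\le2\Lambda+\lambda(2rN+\Lambda)\le\left(\tfrac15+\tfrac29\right)W.$$
The left side is at least $35W/36$, a contradiction. ∎

**Theorem 9.** There is an absolute constant $C_1\ge 1$ such that, under (1), $(G,L)$ is extendable whenever $g\ge3r+C_1\psi(r)$. In particular, $G$ is then $L$-colourable.

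*Proof.* If $\Delta\ge1000r^4$, use Proposition 8. Otherwise apply Proposition 6 repeatedly, with (8) and $s=0$. Outcome (b) increases the number of loose vertices, so eventually (a) occurs. For colourability, add the vertices one at a time. ∎

## 5. From extension to Kempe equivalence

**Lemma 10.** Let $t\ge0$ be an integer with $g\ge3(r+2t)+C_1\psi(r+2t)$. If two colourings $\alpha,\beta$ of $G$ differ on a $t$-sparse set $Z$, then they are equivalent.

*Proof.* We use induction on $|Z|$. Choose $v\in Z$ and put $G'=G-(Z\setminus\{v\})$. From the list of each vertex of $G'$, delete the colours that $\alpha$ or $\beta$ gives to its neighbours in $Z$. Each list loses at most $2t$ colours, and the common colouring of $G-Z$ respects the new lists.

By Theorem 9, moves in $G-Z$ free a colour in the new list of $v$. By the choice of lists, these are also moves in $G$, starting from either $\alpha$ or $\beta$. Perform them on both colourings, and give $v$ the freed colour in both. The resulting colourings differ only on $Z\setminus\{v\}$. ∎

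**Proposition 11.** There is an absolute constant $C_2\ge C_1$ such that, under (1), all colourings of $G$ are equivalent whenever $\Delta<1000r^4$ and $g\ge3r+C_2\psi(r)$.

*Proof.* Take $j$ and $\lambda$ from (8), and put $D=j+11$ and $s=4D+2$. Since $D=O(\psi(r))=O(r)$, we can choose $C_2$ so that (4) holds and Lemma 10 applies with $t=2D$.

We use induction on $|V(G)|$. Fix a vertex $v$ and two colourings of $G$. Call colourings of $G$ *full* and colourings of $G-v$ *partial*. The *difference* of two colourings is the set of vertices of $G-v$ on which they disagree.

Consider sequences that join the two given full colourings and satisfy these rules:

- consecutive partial terms have a difference of size at most $5$;
- consecutive terms of which exactly one is full have a $D$-sparse difference;
- consecutive full terms are equivalent.

Such a sequence exists by the induction hypothesis for $G-v$. It suffices to find one with no partial terms.

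The *score* of a partial colouring is its number of loose vertices in $G-v$. Let $\gamma$ be a partial term of minimum score, with adjacent terms $\gamma^-$ and $\gamma^+$. We replace $\gamma$ by at most three terms, each either full or of larger score. Scores are bounded, so repeating this eliminates all partial terms.

**Case 1: some full colouring has a $(j+6)$-sparse difference from $\gamma$.** Replace $\gamma$ by that colouring. Its difference from an adjacent partial term is $D$-sparse. Its difference from an adjacent full term, together with $v$, is $2D$-sparse, so Lemma 10 applies.

**Case 2: there is no such full colouring.** For each $\gamma'\in\{\gamma^-,\gamma^+\}$, let $Z'$ be its difference from $\gamma$. Reserve extra colours as follows.

- If $\gamma'$ is partial, reserve $\gamma(Z')\cup\gamma'(Z')$ at every vertex.
- If $\gamma'$ is full, reserve at each vertex $z$ the colour $\gamma'(v)$ and the colours $\gamma(y),\gamma'(y)$ for $y\in Z'\cap N(z)$.

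There are at most $s$ extra colours at each vertex. Let $S$ be the set of colours reserved by the first rule. Each loose vertex of $\gamma$ designates a colour outside $S$ whenever it can.

Apply Proposition 6 to $\gamma$. Outcome (a) would put us in Case 1, so (b) holds. Let $M$ be the operation that gives the at most five recoloured vertices their new colours.

No route meets $Z'$, because a route entering $Z'$ would claim a reserved colour. So $M$ avoids $Z'$. The new colours are unreserved, so $M\gamma'$ is a proper colouring. Its difference from $M\gamma$ is again $Z'$. Replace $\gamma$ by
$$M\gamma^-,\quad M\gamma,\quad M\gamma^+.$$
The rules still hold; when $\gamma'$ is full, it is equivalent to $M\gamma'$ by Lemma 10. The term $M\gamma$ has larger score than $\gamma$. It remains to show that $M\gamma'$ has larger score than $\gamma'$ when $\gamma'$ is partial.

In this case every colour outside $S$ has the same class in $\gamma$ and $\gamma'$. Routes use no colour of $S$, so they are intact in $\gamma'$. Neither the old nor the new colours of $M$ lie in $S$.

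Each vertex recoloured by $M$ is tight in $\gamma'$. Otherwise it would have a free colour in $S$, which no route claims. Lemma 4, applied to its $(j+1)$-sparse route $P$, would then give a full colouring differing from $\gamma$ only within $P\cup Z'$. That is Case 1.

The vertex that becomes loose in $M\gamma$ gains a free colour outside $S$. It is therefore loose in $M\gamma'$ as well.

Finally, let $y$ be loose in $\gamma'$. If it has a free colour in $S$, that colour stays free. Otherwise it has a free colour outside $S$, which is also free in $\gamma$. Its designated colour then lies outside $S$, is free in $\gamma'$, and stays free under $M$. So the score increases, as required. ∎

### Proof of Theorem 1

Put $g=\Delta+1-\omega$. If $g$ is below an absolute constant, choose $C$ so that $k\ge\Delta+1$, and use greedy colouring and [13].

Otherwise let $r$ be the largest integer with $3(r+1)+C_2\psi(g)\le g$. Then $r=g/3-O(\psi(g))$, and we may assume $r\ge g/4$. For $C$ large, the hypothesis gives $k\ge\Delta+1-r$. Choosability follows from Theorem 9.

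For recolourability, keep $g$ and $r$ fixed. We prove by induction on $\Delta$ that every graph with $\Delta(G)\le\Delta$ and $\omega(G)\le\Delta+1-g$ is $k$-recolourable for all $k\ge\Delta+1-r$.

If $\Delta+1\le3g$, then $\Delta<12r$ and Proposition 11 applies. Otherwise $\Delta+1-g>\frac23(\Delta+1)$. By King's theorem there is a maximal independent set $I$ meeting every clique of size $\Delta+1-g$.

Take any $k$-colouring and a vertex $v$ of colour $k$. Apply Theorem 9, with $r+1$ in place of $r$ and lists $\{1,\dots,k-1\}$, to the graph induced by $v$ and the vertices not coloured $k$. The resulting moves are Kempe changes of $G$, and they allow $v$ to leave colour $k$. Repeat until that colour is unused, and then give it to every vertex of $I$.

The graph $G-I$ is now $(k-1)$-coloured. It has maximum degree at most $\Delta-1$ and clique number at most $\Delta-g$. By induction, all colourings obtained in this way are linked by Kempe changes. ∎

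### Proof of Corollary 2

Again put $g=\Delta+1-\omega$. Statement 2 follows from $\psi(g)=o(g)$, and so does statement 1 when $g$ is large in terms of $\varepsilon$.

For statement 1 with bounded $g$, put $r=\lfloor\varepsilon g\rfloor$. If $r=0$, colour greedily. Otherwise Proposition 8 applies for large $\Delta$, and we add the vertices one at a time.

For statement 3, the case $k\ge\Delta+1$ is [13]. If $k\le\Delta$, then $g\ge1/\varepsilon$. For small enough $\varepsilon$ this implies $\varepsilon g\le g/3-C\psi(g)$, and Theorem 1 applies. ∎

## 6. Proof of Theorem 3

Take a counterexample with as few vertices as possible. A vertex with $|L(z)|>d(z)$ could be coloured last. So $r(z):=d(z)+1-|L(z)|\ge1$ for all $z$, and the hypothesis becomes
$$|L(z)|-\omega(z)-4r(z)\ge1. \tag{10}$$

Work in the extremal setting with $\lambda=3/2$. Inequalities (2) and Lemma 7 use $r$ only through $d(z)\le|L(z)|-1+r$. They therefore hold with $r(z)$ in its place.

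Consider a good arc $x\to z$ whose reverse is also an arc. Let $p(x,z)$ be the number of loose neighbours of $z$ designating $\alpha(x)$. Call the arc a *clique arc* if $p(x,z)=0$, or if $p(x,z)=1$ and some vertex other than $x$ has an arc to $z$. All other good arcs are *charged*.

Two clique arcs $x\to z$ and $x\to z'$ have adjacent heads. Suppose not, with $p=p(x,z)\ge p(x,z')$. Exchange the colours of $x$ and $z'$, and then give $z$ the old colour of $x$. At most $2p$ loose vertices become tight. The old colour of $z$ becomes free at $z$ and at every tail of an arc into $z$, hence at $2+p>2p$ or more formerly tight vertices. This frees $v$ or contradicts the choice of $\alpha$. So at most $\omega(x)-1$ clique arcs leave $x$.

Let $\ell'(z)$ count the neighbours of $z$ that are descendants at least three generations below $z$. We claim that
$$|B(z)|+\tfrac12\ell'(z)+\sum_{x\to z\text{ charged}}\frac{\rho(x)}{\rho(z)}\ \le\ \tfrac32\Bigl(\max\{|A(z)|,1\}+|B(z)|+h(z)\Bigr). \tag{11}$$

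First suppose that every charged arc into $z$ has its tail in $A(z)$ or has $p\ge2$. There are at most $h(z)$ arcs of the second kind, each contributing at most $3/2$. Each vertex of $B(z)$ contributes at most $3/2$ to the first two terms. Each vertex of $A(z)$ contributes at most $1+\frac12$ if it is a descendant, and at most $3/2$ otherwise. So (11) holds.

In the remaining case, a charged arc $x\to z$ has $p(x,z)=1$ and is the only arc into $z$. Then $x$ is the parent of $z$ and lies in $B(z)$, so $\ell'(z)\le|A(z)|+|B(z)|-1$. The left side of (11) is at most $\frac32|B(z)|+1+\frac12|A(z)|$, and (11) holds again.

By Lemma 7 and $r(z)\ge1$, the right side of (11) is at most $3r(z)+\frac32\ell(z)$.

Every arc from $z$ has a loose head, has its head in $B(z)$, is a clique arc, or is charged. Count all arcs with the weights of their tails, using (2), Lemma 7 and (11). This gives
$$\sum\rho(z)\bigl(|L(z)|-\omega(z)-4r(z)\bigr)\le\tfrac52\sum\rho(z)\ell(z)-\tfrac12\sum\rho(z)\ell'(z).$$

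An edge from $z$ to its ancestor $q\ge3$ generations above contributes $\rho(z)\bigl(\frac52-\frac12(\frac32)^q\bigr)$ to the right side. This equals $\frac{13}{16}\rho(z)$ for $q=3$ and is negative for $q\ge4$. So the right side is at most $\frac{13}{16}W$. By (10), the left side is at least $W$, a contradiction. ∎
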